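\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1.} #2\par\smallskip}

\begin{document}

\title[Isometric embeddings below the Janet dimension]{Isometric embeddings of class $C^{2,\alpha}$ below the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the local isometric embedding problem in dimensions where it is overdetermined. For large $n$, we prove that every $n$-dimensional Riemannian metric of class $C^3$ has local isometric embeddings of class $C^{2,\alpha}$ into $\R^N$ whenever $N\ge n(n+1)/2-n^{\eps}$. Here $\alpha$ and $\eps$ are positive absolute constants. Thus the Janet dimension $n(n+1)/2$, which cannot be lowered for smooth embeddings, is not a lower bound for embeddings with H\"older continuous second fundamental form. The proof corrects the metric by quadratic interactions of waves that oscillate in characteristic directions of the linearized equation.
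\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation}

Let $g$ be a Riemannian metric on an open subset of $\R^n$. A map $u$ into $\R^N$ is isometric if
\begin{equation}\label{iso}
\partial_a u\cdot\partial_b u=g_{ab},\qquad 1\le a\le b\le n.
\end{equation}
The number of equations is the \emph{Janet dimension}
\[
n_*=\frac{n(n+1)}2 .
\]
The least $N$ for which \eqref{iso} is always locally solvable depends on the regularity required of $u$.
\begin{itemize}
\item Analytic metrics have analytic solutions with $N=n_*$ \cite{Janet,Cartan}.
\item If $N<n_*$, a general smooth or analytic metric has no smooth solution, and no $C^k$ solution once $k$ is large in terms of $n$ \cite{GR}.
\item There are always $C^1$ solutions with $N=n+1$ \cite{Nash54,Kuiper}.
\end{itemize}

The class $C^2$ lies between the last two cases. It is the natural class for extrinsic geometry, since the second fundamental form is continuous and satisfies the Gauss equation. Counting parameters in that equation shows that in general one needs $N\ge n^2/6$, so the $C^1$ theory does not extend to this class. On the other hand, the argument that gives $N\ge n_*$ differentiates \eqref{iso} many times, and it says nothing about $C^2$ maps. We refer to \cite{GR,Gromov86,Gromov17} for the general problem of relating dimension and regularity. As far as we know, it has remained open whether there is any $n\ge2$ for which all smooth metrics have local $C^2$ isometric immersions with $N<n_*$. In this article we show that this is the case for all large $n$.

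\subsection{Embeddings below the Janet dimension}

Our main result is the following.

\begin{Theorem}\label{thm_main}
Let $\alpha=10^{-4}$. There are absolute constants $\eps>0$ and $n_0$ with the following property. If $n\ge n_0$ and
\[
N\ge \frac{n(n+1)}2-n^{\eps},
\]
then every point of an $n$-dimensional manifold with a $C^3$ Riemannian metric has a neighborhood that admits an isometric embedding of class $C^{2,\alpha}$ into $\R^N$.
\end{Theorem}

There is no assumption on the curvature, and the excess of equations over unknowns tends to infinity with $n$. In general these embeddings cannot be smooth, even when the metric is analytic.

\begin{Theorem}\label{thm_gap}
Let $n\ge n_0$ and $n_*-n^\eps\le N<n_*$. There is a real analytic metric on a ball in $\R^n$ that has a $C^{2,\alpha}$ isometric embedding into $\R^N$, while no nonempty open subset of the ball has an isometric immersion of class $C^{k}$ into $\R^N$ for $k=nn_*$.
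\end{Theorem}

In particular, a $C^{2,\alpha}$ isometric embedding of an analytic metric need not be a limit of smooth isometric immersions, even locally.

\begin{Remark}
Both results are local. The proof gives a very small $\eps$ and a very large $n_0$, and we do not claim that the exponents are sharp.
\end{Remark}

\subsection{Methods}

For $N<n_*$ the linearization of \eqref{iso} is not surjective, so part of the metric error has to be removed by the quadratic term. In the Nash--Kuiper method this is done with corrugations whose second derivatives are large. To converge in $C^2$ we must use waves whose second derivatives are small. The linear effect of such a wave is much larger than its quadratic effect, unless the wave is an accurate solution of the linearized equation. Its frequency must therefore be a characteristic covector, and its amplitude can vary rapidly only in special directions.

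We arrange that the errors oscillate in just these directions. One stage of the iteration uses finitely many groups of waves, with increasing frequencies. The non-oscillating part of the error is removed by changing the phases of the first group. The oscillating error left by each group is removed by modulating the amplitudes of the next group. After the last group the error is so small, relative to its frequency, that we can forget its structure and start a new stage at a smaller scale.

The compatibility between the groups is expressed by algebraic conditions on the second fundamental form. Their complexity depends on $n_*-N$ but not on $n$. When $n$ is large they can be satisfied on an open set of forms, together with any prescribed Gauss equation.

Several ingredients come from earlier work. The use of oscillations to add a metric, and of smoothing between stages, is due to Nash \cite{Nash54,Nash56}, with quantitative versions in \cite{Kallen,CDS}. Oscillating errors are absorbed into symmetrized gradients in \cite{CHI}. Our rescaled equation is a variant of the von K\'arm\'an system used in \cite{CHIL,IL}. Partitions of unity with different frequencies on overlapping pieces are used in \cite{DS}, and the characteristic variety of \eqref{iso} was studied in \cite{BGY}.

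\subsection{Previous literature and outlook}

For smooth local embeddings with $N=n_*$, results under curvature or genericity assumptions for $n=3,4$ were proved in \cite{BGY,NM}. The recent work \cite{Long} treats all metrics with $n=4$, and refers to \cite{YW} for $n\ge5$. A counterexample with $n=2$ is given in \cite{OpenAI}. Embeddings of class $C^{2,\alpha}$ were constructed in \cite{Jacobowitz,Gunther} by perturbing free maps, which requires $N\ge n_*+n$. The convex integration results of \cite{Kallen,CDS,CHI,CHIL,IL,LL} give solutions of class $C^{1,\theta}$ with $\theta<1$. Theorem \ref{thm_main} has both $N<n_*$ and more than two derivatives.

The following questions are not answered here.
\begin{enumerate}
\item[1.] Is there $c<1/2$ such that smooth metrics have local $C^2$ isometric embeddings with $N\le cn^2$ when $n$ is large?
\item[2.] What is the best regularity that can always be achieved for $N=n_*-1$, and what is the least $n$ for which class $C^2$ is possible?
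\item[3.] Does Theorem \ref{thm_main} have a global version for closed manifolds?
\end{enumerate}

Section \ref{sec_prelim} fixes the notation and defines admissible second fundamental forms. These forms are constructed in Section \ref{sec_algebra}. Section \ref{sec_waves} contains the wave construction for one stage, and Section \ref{sec_iteration} proves Theorems \ref{thm_main} and \ref{thm_gap}. Two auxiliary lemmas are proved in Appendix \ref{sec_appendix}.

\section{Preliminaries}\label{sec_prelim}

\subsection*{Notation}

We write $V=\R^n$ for the space of covectors and $S^2V$ for the symmetric $2$-tensors. The symmetric product is $\xi\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$, and $\xi V=\{\xi\eta\,;\,\eta\in V\}$. For vector valued $F,G$ and a $1$-form $w$ we put
\[
dF\cdot dG=\sum_a dF_a\,dG_a,\qquad (\sym\nabla w)_{ab}=\tfrac12(\partial_aw_b+\partial_bw_a).
\]
We will often use the identity
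\begin{equation}\label{parts}
dF\cdot dG=\sym\nabla(G\cdot dF)-G\cdot\nabla^2F .
\end{equation}
Throughout, $N=n_*-\Delta$ with an integer $\Delta\ge1$, and $r=N-n$.

\subsection*{The Gauss equation}

In an orthonormal normal frame, a second fundamental form is a linear map $h:\R^r\to S^2V$. If $h$ is injective, its image has codimension $n+\Delta$. Let $\cG$ be the linear map from $S^2(S^2V)$ onto the space of algebraic curvature tensors that is given by
\[
\cG(\omega\otimes\omega)_{abcd}=\omega_{ac}\omega_{bd}-\omega_{ad}\omega_{bc}.
\]
Note that $\cG(\xi^2\otimes\xi^2)=0$. We say that $h$ satisfies the \emph{Gauss equation for $R$} if $\cG(\sum_a h_a\otimes h_a)=R$, where the $h_a$ are the images of the standard basis vectors.

\begin{Lemma}\label{lem_gauss}
Let $c\le\binom{\lfloor n/6\rfloor}{2}$. There is a nonempty open set of subspaces $H'\subset S^2V$ of codimension $c$ such that every algebraic curvature tensor equals $\cG(\sum_a h_a\otimes h_a)$ for some basis $(h_a)$ of $H'$.
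\end{Lemma}

The proof is in Appendix \ref{sec_appendix}. Surjectivity of the Gauss map was studied in \cite{BBG}. Arguments with regular sequences of quadrics and with spaces spanned by squares, which we also use, appear in \cite[Section 2]{Long}, where the second of these is attributed to \cite{YW}.

\subsection*{Admissible forms}

A covector $\xi$ is characteristic for $h$ if $h(\nu)\in\xi V$ for some $\nu\ne0$. By \eqref{parts}, a normal wave with frequency $\xi$ and polarization $\nu$ then solves the linearized equation to leading order, after a tangential correction. The next definition lists the properties of the characteristic covectors that we will need.

\begin{Definition}
A linear map $h_0:\R^r\to S^2V$ is \emph{admissible} if there are a closed ball $\cO$ of injective maps centered at $h_0$, disjoint finite sets $J_0=\{1,2\},J_1,\dots,J_{138}$, and linearly independent covectors $\xi_j$, $j\in\bigcup_sJ_s$, depending smoothly on $h\in\cO$, such that (A1)--(A6) below hold for $h\in\cO$. Here
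\[
W_s=\spn\{\xi_j\,;\,j\in J_0\cup\dots\cup J_s\},\qquad W_{-1}=\{0\}.
\]
A polynomial in $t=\sum t_i\xi_i\in W_{s-1}$ means a polynomial in the $t_i$ whose coefficients are smooth in $h$. The notation $O(|t|^{100})$ stands for such a polynomial with no terms of degree below $100$.
\begin{enumerate}
\item[(A1)] For $j\in J_s$ there are polynomials $\nu_j(t)\in\R^r$ and $w_j(t)\in V$ in $t\in W_{s-1}$, with $|\nu_j(0)|=1$ and
\[
h(\nu_j(t))=(\xi_j+t)w_j(t)+O(|t|^{100}).
\]
\item[(A2)] If $i\ne j$, the coefficients of $\nu_i$ are orthogonal to those of $\nu_j$.
\item[(A3)] For $j\in J_s$ and $\omega\in S^2W_{s-1}$ there are polynomials $\nu_{j,\omega}$ and $w_{j,\omega}$, linear in $\omega$, with
\[
h(\nu_{j,\omega}(t))=\omega+(\xi_j+t)w_{j,\omega}(t)+O(|t|^{100}).
\]
\item[(A4)] For each $s$, one has $\sum_{j\in J_s}\xi_j^2\in\im h$.
\item[(A5)] $\im h+\xi_1V+\xi_2V=S^2V$.
\item[(A6)] For $s\ge1$ and $0\ne\zeta\in W_{s-1}$,
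\[
h(\{\nu_1,\nu_2\}^\perp)+\zeta V+\spn\{\xi_j^2\,;\,j\in J_s\}=S^2V .
\]
\end{enumerate}
\end{Definition}

Since $W_{-1}=\{0\}$, the polynomials $\nu_1$ and $\nu_2$ are just orthonormal vectors.

\subsection*{A partition of unity}

For $l\in\Z^n$ let $Q_l=l+[-2,2]^n$. The following lemma is also proved in the appendix.

\begin{Lemma}\label{lem_partition}
There is a real $\chi\in C^\infty(\R^n)$ supported in $Q_0$ such that the translates $\chi_l=\chi(\,\cdot-l)$ satisfy $\sum_l\chi_l^2=1$ and have the following property. For any smooth $1$-form $\theta$ on an open set $\Omega$ there are smooth functions $q_l$ on $\Omega$ with
\[
\sum_l\chi_l^2\,dq_l=\theta,\qquad \|q_l\|_{C^p(Q_l\cap\Omega)}\le C_p\|\theta\|_{C^p(\Omega)}\quad(p\ge0).
\]
\end{Lemma}

\section{Construction of admissible forms}\label{sec_algebra}

The assumption that $n$ is large is needed only for the following result.

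\begin{Theorem}\label{thm_algebra}
There are absolute constants $\eps>0$ and $n_0$ such that if $n\ge n_0$ and $1\le\Delta\le n^\eps$, then for every algebraic curvature tensor $R$ some admissible $h_0$ satisfies the Gauss equation for $R$.
\end{Theorem}

\begin{proof}
We first write the required identities in an abstract vector space $U$ that does not depend on $n$. Then we show that they persist when $h$ is perturbed.

\step{1}{The quadratic relations.}

We define spaces $U_s$, with distinguished bases, and subspaces $K_s\subset S^2U_s$, with distinguished generators. Start from $U_{-1}=K_{-1}=\{0\}$ and $J_0=\{1,2\}$. For $s\ge1$ let $J_s$ consist of the next
\begin{equation}\label{Js}
|J_s|=\Delta+3+\dim W_{s-1}+\dim K_{s-1}
\end{equation}
positive integers. To pass from $s-1$ to $s$, first add basis vectors $\xi_j$, $j\in J_s$, and the generator $\sum_{j\in J_s}\xi_j^2$. The space $W_s$ is spanned by all the $\xi_j$ introduced so far.

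Let $\gamma$ run over the multi-indices with $|\gamma|<100$ whose entries are indexed by $J_0\cup\dots\cup J_{s-1}$. Let $M_s$ be their number, so that $M_0=1$. Given $j\in J_s$ and $\omega\in S^2W_{s-1}$, adding a \emph{chain for $(j,\omega)$} means adding new basis vectors $z_\gamma$ and new generators
\[
\theta_0=\xi_jz_0+\omega,\qquad \theta_\gamma=\xi_jz_\gamma+\sum_{i:\,\gamma_i>0}\xi_iz_{\gamma-e_i}\quad(\gamma\ne0).
\]
The polynomial $\theta(t)=\sum t^\gamma\theta_\gamma$ of the chain satisfies
\begin{equation}\label{chain}
\theta(t)=\omega+(\xi_j+t)\sum_\gamma t^\gamma z_\gamma+O(|t|^{100}),\qquad t=\sum t_i\xi_i .
\end{equation}
For each $j\in J_s$ we add one chain for every monomial $\omega=\xi_i\xi_{i'}\in S^2W_{s-1}$, and $jM_s^2$ separate chains with $\omega=0$. This defines $U_s$ and $K_s$.

Put $U=U_{138}$, $K=K_{138}$ and $n'=\dim U$. The monomial $\xi_jz_\gamma$ in $\theta_\gamma$ occurs in no other generator. Hence the generators are linearly independent, and $\dim K\le n'$. At each of the $139$ steps, $\dim U_s$ is bounded by a fixed polynomial in $\Delta$ and $\dim U_{s-1}$. Thus $n'$ is bounded by a fixed polynomial in $\Delta$. We can therefore choose $\eps$ and $n_0$ so that
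\begin{equation}\label{nlarge}
n\ge n'+(n'+1)(n'+\Delta),\qquad \binom{\lfloor n/6\rfloor}2\ge2n .
\end{equation}
We identify $U$ with a subspace of $V$ and write $V=U\oplus V'$.

\step{2}{Orthogonality.}

Suppose that $K$ carries an inner product. For $j=1,2,\dots$ in turn, with $j\in J_s$, choose a nontrivial linear combination $\vartheta_j(t)$ of the polynomials of the chains for $(j,0)$, so that its coefficients are orthogonal to those of all $\vartheta_i$ with $i<j$. This is possible because it imposes at most $(j-1)M_s^2$ homogeneous linear equations on $jM_s^2$ unknowns. The generators are independent, so we may normalize $|\vartheta_j(0)|=1$.

Each time, we restrict to a smaller nonempty open set of inner products on which the linear system has constant rank and the solution can be chosen smoothly. This gives a nonempty open set $\Gamma$ of inner products on which all the $\vartheta_j$ are smooth. Fix an inner product in $\Gamma$, and let $K''\subset K$ be the orthogonal complement of $\vartheta_1$ and $\vartheta_2$.

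\step{3}{Stability of the relations.}

Let $\pi:S^2V\to\R^{n+\Delta}$ be a linear map that vanishes on $K$. We claim that for generic such $\pi$ the map
\begin{equation}\label{submersion}
\operatorname{Hom}(U,V)\to\operatorname{Hom}(K,\R^{n+\Delta}),\qquad X\mapsto\pi\circ S^2X|_K,
\end{equation}
is a submersion at the inclusion $U\to V$. The condition is Zariski open, so one example is enough.

For a basis vector $x$ of $U$, define $\pi_x:V'\to\R^{n+\Delta}$ by $\pi_xv=\pi(xv)$. These maps may be prescribed arbitrarily, since $K\subset S^2U$. We only use variations $\dot x\in V'$ of the basis vectors. Choose each $\pi_{\xi_j}$ to be injective, so that its image has codimension $c=n'+\Delta$. By \eqref{nlarge} we can do this so that for each $s$ the images with $j\in J_s$ span $\R^{n+\Delta}$. The components of the differential belonging to the generators $\sum_{J_s}\xi_j^2$ are
\[
2\sum_{j\in J_s}\pi_{\xi_j}\dot\xi_j,\qquad 0\le s\le138 .
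\]
They form a surjective system. Since $|J_s|\ge2$, the projection of its kernel to any one unknown $\dot\xi_j$ has codimension at most $c$ in $V'$.

Now add the generators $\theta_\gamma$ one at a time, with $|\gamma|$ nondecreasing within each chain. Suppose that after $m$ additions the system is surjective, and that the projection of its kernel $Z$ to each $\dot\xi_j$ has codimension at most $(m+1)c$. The next component has the form
\[
\pi_{\xi_j}\dot z+\pi_z\dot\xi_j+T,\qquad z=z_\gamma .
\]
Here $\dot z$ and $\pi_z$ have not occurred before, and $T$ is an already determined linear function of the earlier unknowns. Since $m<n'$, \eqref{nlarge} gives a $c$-dimensional subspace $Z'\subset Z$ on which the projection to $\dot\xi_j$ is injective. Choose $\pi_z$ so that $\pi_z\dot\xi_j+T$ maps $Z'$ onto a complement of $\im\pi_{\xi_j}$. The enlarged system is then surjective, and its kernel projects onto a subspace of $Z$ of codimension at most $c$. This completes the induction and proves the claim.

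\step{4}{The spanning conditions.}

Let $c'=n+\Delta+\dim K$. By \eqref{nlarge}, $c'\le2n-1$. Consider a generic subspace $H'\subset S^2V$ of codimension $c'$. Then $H'\cap K=\{0\}$, the space $H=K\oplus H'$ has codimension $n+\Delta$, and Step 3 applies to a map $\pi$ with kernel $H$. As $\xi_1V+\xi_2V$ has dimension $2n-1$, we also have
\begin{equation}\label{span1}
H'+\xi_1V+\xi_2V=S^2V .
\end{equation}

For $s\ge1$ and $0\ne\zeta\in W_{s-1}$, put
\[
T_\zeta=K''+\zeta V+\spn\{\xi_j^2\,;\,j\in J_s\}.
\]
Take the generators added at steps $s,s+1,\dots,138$, and replace $\sum_{J_s}\xi_j^2$ by its individual terms. The resulting tensors are independent modulo $W_{s-1}V$, as one sees by looking first at the monomials $\xi_jz_\gamma$ and then at the squares. Since $\dim\zeta V=n$ and $K''$ has codimension two in $K$, \eqref{Js} gives
\[
\dim T_\zeta\ge n+(\dim K-\dim K_{s-1}-1+|J_s|)-2=c'+\dim W_{s-1}.
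\]
For fixed $\zeta$, the set of $H'$ with $H'+T_\zeta\ne S^2V$ therefore has codimension greater than $\dim W_{s-1}$. The union of these sets over $\zeta$ is semialgebraic and has positive codimension. Thus a generic $H'$ satisfies
\begin{equation}\label{span2}
H'+T_\zeta=S^2V\qquad\text{for all $s\ge1$ and $0\ne\zeta\in W_{s-1}$.}
\end{equation}

\step{5}{Choice of $h_0$.}

Fix a generic $H'$ in the open set of Lemma \ref{lem_gauss}. We have $\dim K+\dim H'=r$. Let $h_0$ map the first $\dim K$ standard basis vectors to an orthonormal basis of $K$, and the remaining ones to a basis of $H'$. By Lemma \ref{lem_gauss}, the second basis can be chosen so that $h_0$ satisfies the Gauss equation for $R$.

For $h$ near $h_0$, let $\pi$ depend smoothly on $h$ and have kernel $\im h$. The implicit function theorem, applied to \eqref{submersion}, gives a smooth family of injective maps $X_h:U\to V$ such that $S^2X_h(K)\subset\im h$ and $X_{h_0}$ is the inclusion. The map
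\[
\iota_h=h^{-1}\circ S^2X_h:K\to\R^r
\]
pulls back the Euclidean inner product to an element of $\Gamma$. Form the $\vartheta_j$ with this inner product, put $\nu_j=\iota_h\vartheta_j$, and use $X_h\xi_j$ as the covectors. Then (A1) and (A2) follow from \eqref{chain} and Step 2. Applying $\iota_h$ to the chains with $\omega\ne0$ gives (A3), and (A4) holds by construction. Finally, (A5) and (A6) hold at $h_0$ by \eqref{span1} and \eqref{span2}. They remain true near $h_0$, because $\zeta$ may be restricted to the unit sphere.
\end{proof}

\section{Wave construction}\label{sec_waves}

We now carry out one stage of the iteration in rescaled variables. The unknown $F$ represents a normal displacement, $w$ represents a tangential one, and $E$ is the metric error.

\begin{Theorem}\label{thm_waves}
Let $h_0$ be admissible, with ball $\cO$. Let $\Omega\subset\R^n$ be an open ball, and let $h:\Omega\to\cO$ and $E:\Omega\to S^2V$ be smooth maps with
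\[
|\nabla^{p+1}h|\le C_p\rho^{-100},\qquad |\nabla^pE|\le C_p\rho^{-159}\qquad(p\ge0).
\]
If $\rho$ is large enough, there are smooth $F:\Omega\to\R^r$ and $w:\Omega\to V$ such that
\begin{gather*}
|\sym\nabla w+dF\cdot dF-2h(F)-E|\le C\rho^{-567},\\
\|F\|_{C^2}\le C\rho^{-3},\qquad |\nabla^3F|\le C\rho^{97},\qquad |\nabla^pF|+|\nabla^pw|\le C'_p\rho^{188p}\quad(p\ge0).
\end{gather*}
The constants $C$, $C_p'$ and the lower bound for $\rho$ depend only on the admissible data and on the sequence $(C_p)$.
\end{Theorem}

\begin{proof}
We use the parameters
\[
\lambda=\rho^{50},\qquad \lambda_s=\rho^s\lambda,\qquad \epsilon_s=\lambda_s^{-1}+\lambda^{-2}\le2\lambda^{-1},\qquad e_s=\rho^{-153-3s},
\]
where $0\le s\le138$. The objects in (A1)--(A6) become functions of $y\in\Omega$ through $h(y)$. They are bounded, and their derivatives of positive order are bounded by constants times $\lambda^{-2}$. We write
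\[
\cR(F)=dF\cdot dF-2h(F)-E .
\]

\step{1}{Wave sums.}

We only consider $l\in\Z^n$ for which $Q_l$ meets $\Omega$, and we fix $y_l\in Q_l\cap\Omega$. Choose $\mu_l\in[1,2]$ depending only on $l$ modulo $5\Z^n$, so that the $5^n$ values are linearly independent over the rationals. For $j\in J_s$ define the linear phase
\[
\phi_{jl}(y)=\lambda_s\mu_l\,\xi_j(y_l)\cdot y .
\]
A \emph{label} is a finitely supported array of integers $k=(k_{jl})$ such that the cubes $Q_l$ occurring in its nonzero entries have a common point. Put
\[
\phi_k=\sum_{j,l}k_{jl}\phi_{jl},\qquad \zeta_k(y)=\sum_s\sum_{j\in J_s}\sum_lk_{jl}\lambda_s\mu_l\,\xi_j(y).
\]
The \emph{level} of $k\ne0$ is the largest $s$ such that $k_{jl}\neq0$ for some $j\in J_s$ and some $l$.

A \emph{wave sum} is an expression
\[
a=\sum_ka_k(y)e^{i\phi_k(y)},\qquad a_{-k}=\overline{a_k},
\]
over labels with $\sum|k_{jl}|\le C$. The amplitude $a_k$ is smooth on $\Omega$, and it is supported in each cube that occurs in $k$. Thus only boundedly many terms are nonzero at any point. The amplitudes are part of the data, and wave sums are added, multiplied and differentiated term by term. We call $a_0$ the \emph{mean}. Amplitudes take values in complexified spaces, and all products are extended bilinearly.

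We say that $a$ has \emph{size} $\tau$, and write $a=O(\tau)$, if $|\nabla^pa_k|\le C_p\tau$ for all $p$ and $k$. The construction involves a bounded number of operations, so all such constants will be independent of $\rho$ and $\Omega$.

Distinct cubes with a common point have distinct $\mu_l$. Hence each sum $\sum_lk_{jl}\mu_l$ with a nonzero term is bounded away from zero. If $k$ has level $s$, it follows that
\begin{equation}\label{zeta}
\zeta_k\in W_s,\qquad C^{-1}\lambda_s\le|\zeta_k|\le C\lambda_s .
\end{equation}
On the support of $a_k$ we have $d\phi_k-\zeta_k=O(\lambda_s\lambda^{-2})$. So if $a_k=O(\tau)$, then
\begin{equation}\label{derivative}
d(a_ke^{i\phi_k})=\big(i\zeta_ka_k+O(\tau\lambda_s\epsilon_s)\big)e^{i\phi_k}.
\end{equation}

For tensor valued wave sums, write $T\equiv T'$ if $T-T'=\sym\nabla w$ for a wave sum $w=O(1)$. If $k$ has level $s$ and $z_k=O(\tau)$ is a covector amplitude with $\tau\le1$, then \eqref{derivative} gives
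\begin{equation}\label{gauge}
\lambda_s^{-1}\zeta_kz_k\,e^{i\phi_k}\equiv O(\tau\epsilon_s)e^{i\phi_k}.
\end{equation}
This is always used together with its complex conjugate. By \eqref{parts} we also have $dF\cdot dG\equiv-G\cdot\nabla^2F$ whenever $G$ and $dF$ have size $1$.

Finally, we say that $G$ has \emph{weight} $A$ if its terms of level $s$ have size $A\lambda_s^{-2}$ for each $s$, and its mean has size $A\lambda^{-1}$. In that case \eqref{derivative} gives $dG=O(A\lambda^{-1})$ and
\begin{equation}\label{hessian}
\nabla^2G=-\sum_{k\ne0}\zeta_k^2\,G_ke^{i\phi_k}+O(A\lambda^{-1})=O(A).
\end{equation}

\step{2}{Waves of level zero.}

Let $\delta_0=\rho^{-106}$. Given real functions $q_{jl}=O(1)$ on $Q_l\cap\Omega$, $j=1,2$, define $F^0[q]=f_1\nu_1+f_2\nu_2$ by
\[
f_j=\frac{\sqrt{2\delta_0}}{\lambda}\sum_l\frac{\chi_l}{\mu_l}\cos\psi_{jl},\qquad \psi_{jl}=\phi_{jl}+\mu_lq_{jl}.
\]
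The factors $e^{\pm i\mu_lq_{jl}}$ are included in the amplitudes. The $f_j$ have size $\rho^{-103}$ and weight $\rho^{-3}$. We claim that
\begin{equation}\label{levelzero}
dF^0\cdot dF^0-2h(F^0)\equiv\delta_0\sum_{j=1}^2\Big(\xi_j^2+\frac2\lambda\,\xi_j\sum_l\chi_l^2\,dq_{jl}\Big)+T[q],
\end{equation}
where $T[q]$ has size $\rho^{-153}$ and its mean has size $\delta_0\lambda^{-2}$.

Indeed, $h(\nu_j)=\xi_jw_j$ by (A1). So \eqref{gauge} shows that $h(F^0)\equiv O(\rho^{-153})$, with zero mean. Since $\nu_1,\nu_2$ are orthonormal, $dF^0\cdot dF^0=df_1^2+df_2^2+O(\delta_0\lambda^{-3})$. Moreover,
\[
df_j=\sqrt{2\delta_0}\sum_l\Big(-\chi_l\big(\xi_j(y_l)+\lambda^{-1}dq_{jl}\big)\sin\psi_{jl}+\frac{d\chi_l}{\lambda\mu_l}\cos\psi_{jl}\Big).
\]
The mean of $df_j^2$ is therefore
\[
\delta_0\sum_l\Big(\chi_l^2\big(\xi_j(y_l)+\lambda^{-1}dq_{jl}\big)^2+(\lambda\mu_l)^{-2}(d\chi_l)^2\Big).
\]
This is the $j$th term in \eqref{levelzero} up to $O(\delta_0\lambda^{-2})$. Every other amplitude of $df_j^2$ is a multiple of $\xi_j^2$ of size $\delta_0$, up to $O(\delta_0\lambda^{-1})$, and its $\zeta_k$ is parallel to $\xi_j$. By \eqref{gauge} these terms are $\equiv O(\delta_0\lambda^{-1})$, with zero mean. This proves \eqref{levelzero}.

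The amplitudes of $T[q]$ are polynomials in the $e^{\pm i\mu_lq_{jl}}$ and the derivatives of $q$. Their coefficients are independent of $q$ and have the stated sizes. Hence, if $\dot q=O(\tau)$ with $\tau\le1$, then $T[q+\dot q]-T[q]$ satisfies the same two bounds multiplied by $\tau$.

\step{3}{The induction hypothesis.}

For $s=0,\dots,138$ we will construct a wave sum $F=F^0[q]+F^1+F^2$, with $q=O(1)$ and with no terms of level above $s$, such that the following hold.
\begin{enumerate}
\item[(H1)] $F^1$ is a sum of boundedly many terms $f\nu$. Here $f$ is a scalar wave sum of weight $\rho^{-22}$, and $\nu$ is a coefficient of some $\nu_j$ with $j\in J_1\cup\dots\cup J_s$.
\item[(H2)] $F^2$ has weight $\lambda^{-1}$, and its amplitudes of level $0$ are orthogonal to $\nu_1$ and $\nu_2$.
\item[(H3)] $\cR(F)\equiv Y$, where $Y=O(e_s)$ and $Y_0=O(\rho^{-6}e_s)$.
\end{enumerate}
Such an $F$ has weight $\rho^{-3}$, and in particular $dF=O(\lambda^{-1})$. Orthogonality will be used in the following form. If $f\nu$ is one of the terms of $F^0$ or $F^1$, and the amplitudes of $G=O(\tau)$ are orthogonal to $\nu$, then
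\begin{equation}\label{orth}
G\cdot\nabla^2(f\nu)=2\,df\,(G\cdot d\nu)+f\,G\cdot\nabla^2\nu=O(\tau\lambda^{-2}).
\end{equation}

For $s=0$ take $q=0$, $F^1=0$, and
\[
F^2=\tfrac12\delta_0\,h^{-1}(\xi_1^2+\xi_2^2),
\]
which is defined by (A4). It consists of a mean of size $\delta_0\le\lambda^{-2}$, so (H2) holds. The terms $2\,dF^0\cdot dF^2$, $dF^2\cdot dF^2$ and $E$ all have size $\rho^{-159}=\rho^{-6}e_0$. Thus (H3) follows from \eqref{levelzero}.

In Steps 4--6 we fix $1\le s\le138$, assume that $F$ has been constructed for $s-1$, and prove the hypothesis for $s$.

\step{4}{Approximate solutions of the linearized equation.}

Define
\[
\cL G=-2h(G)-2G\cdot\nabla^2F,\qquad\text{so that}\qquad \cR(F+G)\equiv\cR(F)+\cL G+dG\cdot dG .
\]
Let $j\in J_s$. A label has \emph{type $j$} if it has level $s$ and $k_{il}=0$ for all $i\in J_s\setminus\{j\}$ and all $l$. A wave sum has type $j$ if all its labels do. Such a sum has zero mean, and it keeps its type when it is multiplied by $F$ or by derivatives of $F$. For a label of type $j$ we have
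\[
\zeta_k=\kappa_k\lambda_s(\xi_j+t_k),\qquad t_k=t_{-k}\in W_{s-1}.
\]
Here $\kappa_k=\sum_lk_{jl}\mu_l$ is bounded and bounded away from zero, and the coordinates of $t_k$ are constants of size $\rho^{-1}$. The remainders in (A1) and (A3) at $t=t_k$ are thus $O(\lambda^{-2})$.

\smallskip
\noindent{\it Claim (a).} Let $T=O(\tau)$, $\tau\le1$, have type $j$ and amplitudes in $S^2(W_{s-1}+\R\xi_j)$. Then there is $G=O(\tau)$ of type $j$ such that $\cL G+T\equiv O(\tau\lambda^{-1})$, with a remainder of type $j$.
\smallskip

To see this, write $T_k=\omega_k+(\xi_j+t_k)z_k$, where $\omega_k\in S^2W_{s-1}$ and $\omega_k,z_k=O(\tau)$. Put $G_k=\frac12\nu_{j,\omega_k}(t_k)$. By (A3) and \eqref{gauge}, $T-2h(G)\equiv O(\tau\epsilon_s)$. By \eqref{hessian},
\[
-2G\cdot\nabla^2F=T'+O(\tau\lambda^{-1}),
\]
where $T'=O(\rho^{-3}\tau)$ has type $j$ and amplitudes in $S^2W_{s-1}$. Now repeat the argument with $T'$ in place of $T$. After $17$ rounds the remaining term has size $\rho^{-51}\tau$, and the sum of the corrections proves the claim.

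\smallskip
\noindent{\it Claim (b).} Let $f=O(\tau)$, $\tau\le1$, be a scalar wave sum of type $j$, and put
\begin{equation}\label{wave}
G=\sum_kf_k\,\nu_j(t_k)e^{i\phi_k}.
\end{equation}
Then there is $G'=O(\tau\lambda^{-1})$ of type $j$ such that $\cL(G+G')\equiv O(\tau\epsilon_s)$, with a remainder of type $j$.
\smallskip

Indeed, $h(G)\equiv O(\tau\epsilon_s)$ by (A1) and \eqref{gauge}. By (A2) and \eqref{orth}, we have $G\cdot\nabla^2(F^0+F^1)=O(\tau\lambda^{-2})$. By (H2) and \eqref{hessian},
\[
-2G\cdot\nabla^2F^2=T+O(\tau\lambda^{-2}),
\]
where $T=O(\tau\lambda^{-1})$ has type $j$ and amplitudes in $S^2W_{s-1}$. Claim (a), applied to $T$, gives $G'$.

\step{5}{Removing the oscillating part of the error.}

Let $Y$ be as in (H3) for $s-1$, and put
\[
e=e_{s-1}=\rho^{-150-3s},\qquad \delta=\rho^6e,\qquad P=\delta^{1/2}\lambda_s^{-1}=\rho^{-122-5s/2}.
\]
For $j\in J_s$, let $b_j=O(\rho^{-6})$ be a scalar wave sum with zero mean and with levels below $s$. It will be chosen shortly. Define $G_j$ by \eqref{wave} with
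\[
f=\sqrt2\,P\,(1+b_j)\sum_l\frac{\chi_l}{\mu_l}\cos\phi_{jl},
\]
and let $G=\sum_{j\in J_s}G_j$.

We first compute $dG\cdot dG$. By \eqref{derivative},
\[
dG_j=\sum_ki\zeta_kf_k\,\nu_j(t_k)e^{i\phi_k}+O(\delta^{1/2}\lambda^{-1}).
\]
The displayed sums have size $\delta^{1/2}$, and by (A2) they are orthogonal for different $j$. Up to $O(\delta\lambda^{-1})$, the tensor $dG\cdot dG$ is therefore the sum of their squares. We split the $j$th square according to its degree in $b_j$.
\begin{itemize}
\item The part of degree zero is $2\delta\,\xi_j^2\,(\sum_l\chi_l\sin\phi_{jl})^2$. By \eqref{gauge} it is $\equiv\delta\xi_j^2+O(\delta\lambda^{-1})$.
\item The part of degree two is $O(\delta\rho^{-12})$.
\item In the part of degree one, the terms of level $s$ form a wave sum $T_j=O(e)$ of type $j$, with amplitudes in $S^2(W_{s-1}+\R\xi_j)$. In the other terms the phase $\phi_{jl}$ cancels. Their sum is $\delta\sum_kb_{j,k}\Theta_{j,k}e^{i\phi_k}$, where, with $t_{kl}=\zeta_k/(\lambda_s\mu_l)$,
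\[
\Theta_{j,k}=\sum_l\chi_l^2\sum_\pm\big(\nu_j(0)\cdot\nu_j(\pm t_{kl})\big)\,\xi_j(\xi_j\pm t_{kl})=2\xi_j^2+O(\rho^{-1}).
\]
\end{itemize}
Since $\delta\rho^{-12}=\rho^{-6}e$, we obtain
\begin{equation}\label{quadratic}
dG\cdot dG\equiv\sum_{j\in J_s}\Big(\delta\xi_j^2+T_j+\delta\sum_kb_{j,k}\Theta_{j,k}e^{i\phi_k}\Big)+O(\rho^{-6}e).
\end{equation}

Next we choose the $b_j$. For each nonzero label $k$ of $Y$, of level $s'<s$, consider the linear equation
\begin{equation}\label{solve}
Y_k+\sum_{j\in J_s}\delta b_{j,k}\Theta_{j,k}-2h(D_k)=\lambda_{s'}^{-1}\zeta_kz_k,\qquad D_k\perp\nu_1,\nu_2,
\end{equation}
for the unknowns $\delta b_{j,k}$, $D_k$ and $z_k$. Its coefficients are real and of size $1$. By (A6), \eqref{zeta} and compactness, it is uniformly surjective when $\rho$ is large. We take the solution of least norm at each point. This solution has size $e$, it is supported in the support of $Y_k$, and it satisfies $b_{j,-k}=\overline{b_{j,k}}$ and $D_{-k}=\overline{D_k}$. Thus $b_j=O(\rho^{-6})$, as required. Put $D=\sum_{k\ne0}D_ke^{i\phi_k}$.

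There are three more corrections. Let $G'=O(P\lambda^{-1})$ be the sum of the terms given by Claim (b) for the $G_j$. Let $G''=O(e)$ be the sum of the terms given by Claim (a) for the $T_j$. Using (A4), let
\[
D'=\tfrac12\delta\,h^{-1}\Big(\sum_{j\in J_s}\xi_j^2\Big).
\]
We replace $F^1$ by $F^1+G$ and $F^2$ by $F^2+B$, where $B=G'+G''+D+D'$.

Properties (H1) and (H2) are preserved. Indeed,
\[
P\lambda_s^2=\rho^{-22-s/2},\qquad e\lambda_s^2=\rho^{-50-s},\qquad \delta\le\lambda^{-2},
\]
and the only terms of level $0$ in $B$ are those of $D$.

It remains to estimate the new error. We have
\[
dB=O(\delta^{1/2}\lambda^{-1}+e\lambda_s+\delta)=O(\delta^{1/2}\rho^{-28}),
\]
so $d(G+B)\cdot d(G+B)=dG\cdot dG+O(\delta\rho^{-28})$. The linear terms satisfy
\begin{align*}
\cL(G+G')&\equiv O(P\epsilon_s)\quad\text{with zero mean},\\
\cL G''&\equiv-\textstyle\sum_jT_j+O(e\lambda^{-1}),\\
\cL D&=-2h(D)+O(e\rho^{-22}),\\
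\cL D'&\equiv-2h(D')+2\,dF\cdot dD'=-\delta\textstyle\sum_j\xi_j^2+O(\delta\lambda^{-1}).
\end{align*}
In the third line we used \eqref{orth} for $F^0$, and \eqref{hessian} for $F^1$ and $F^2$. Since $s\le138$,
\[
P\epsilon_s=\rho^{-172-7s/2}+\rho^{-222-5s/2}\le2e_s .
\]
Add these formulas to $Y$ and \eqref{quadratic}, and use \eqref{solve} and \eqref{gauge}. Apart from the term $O(P\epsilon_s)$, which has zero mean, everything that remains has size $\rho^{-6}e=\rho^{-3}e_s$. The new $F$ therefore satisfies
\begin{equation}\label{halfway}
\cR(F)\equiv Y',\qquad Y'=O(e_s),\qquad Y'_0=O(\rho^{-3}e_s).
\end{equation}

\step{6}{Removing the mean.}

Let $\sigma=\rho^{-3}e_s$ and $\tau=\sigma\lambda/\delta_0=\rho^{-3s}$. By (A5) we can write
\[
Y_0'=2h(D'')-2\delta_0\lambda^{-1}(\xi_1\theta_1+\xi_2\theta_2),
\]
with non-oscillating $D''=O(\sigma)$ and $\theta_j=O(\tau)$. Lemma \ref{lem_partition} gives $\dot q_{jl}=O(\tau)$ with $\sum_l\chi_l^2\,d\dot q_{jl}=\theta_j$. We replace $q$ by $q+\dot q$, and then $F^2$ by $F^2+D''$. This preserves (H1) and (H2).

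By \eqref{levelzero}, these changes cancel $Y_0'$ and produce three further terms.
\begin{itemize}
\item The difference $T[q+\dot q]-T[q]$ has size $\rho^{-153}\tau=e_s$, and its mean has size $\delta_0\lambda^{-2}\tau=\sigma\lambda^{-1}$.
\item The change $\dot F=\dot f_1\nu_1+\dot f_2\nu_2$ of $F^0$ has only terms of level $0$, and its size is $\rho^{-103}\tau=\lambda e_s$. It contributes
\[
2\,d\dot F\cdot d(F^1+F^2)\equiv-2\dot F\cdot\nabla^2(F^1+F^2).
\]
By \eqref{orth}, $\dot F\cdot\nabla^2F^1=O(e_s\lambda^{-1})$. By (H2) and \eqref{hessian}, for $j=1,2$ the wave sum $\nu_j\cdot\nabla^2F^2$ has size $\lambda^{-1}$, and its terms of level $0$ have size $\lambda^{-2}$. Only the latter contribute to the mean of the product. Hence $\dot F\cdot\nabla^2F^2=O(e_s)$, with mean $O(e_s\lambda^{-1})$.
\item The terms $2\,dF\cdot dD''+dD''\cdot dD''$ have size $\sigma\lambda^{-1}$.
\end{itemize}
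Together with \eqref{halfway}, this gives an error of size $e_s$ whose mean has size $e_s\lambda^{-1}$. Thus (H3) holds for $s$, and the induction is complete.

\step{7}{The final estimates.}

Take $s=138$. Then $e_s=\rho^{-567}$ and $\lambda_s=\rho^{188}$. By (H3) there is a wave sum $w=O(1)$ with $\sym\nabla w+\cR(F)=O(\rho^{-567})$. The bounds for $\nabla^pF$ and $\nabla^pw$ follow from \eqref{derivative}. The $C^2$ bound holds because $F$ has weight $\rho^{-3}$.

For the third derivatives, note that $|\nabla^3F^0|\le C\rho^{47}$ and that the mean of $F$ has size $1$. The increment $G+B$ in Step 5 has size $P$ and levels at most $s$. Its third derivatives are therefore bounded by $CP\lambda_s^3=C\rho^{28+s/2}\le C\rho^{97}$.
\end{proof}

\section{Proofs of the main results}\label{sec_iteration}

We obtain the embedding by applying Theorem \ref{thm_waves} on a sequence of rapidly decreasing scales. The corrections are small in $C^2$, so the second fundamental form stays in the fixed ball $\cO$.

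\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\eps$ and $n_0$ be as in Theorem \ref{thm_algebra}. It is enough to treat $N=n_*-\Delta$ with $\Delta=\lfloor n^\eps\rfloor$.

\step{1}{The initial map.}

Choose coordinates centered at the given point, with $g(0)=I$ and $\nabla g(0)=0$. Let $h_0$ be an admissible form that satisfies the Gauss equation for the curvature tensor of $g$ at $0$. Let $f:\R^n\to\R^r$ be the homogeneous quadratic map with $\nu\cdot\nabla^2f=h_0(\nu)$. By the Gauss equation, the quadratic Taylor polynomial of $g-I-df\cdot df$ has zero linearized curvature. By Saint-Venant's compatibility theorem it equals $2\sym\nabla a$ for a homogeneous cubic map $a:\R^n\to\R^n$. Then
\[
u_0(x)=(x+a(x),f(x))\qquad\text{satisfies}\qquad du_0\cdot du_0=g+O(|x|^3).
\]

For a linear map $A:\R^n\to\R^N$ near $du_0(0)$, choose an isometry $\mathbf n(A)$ from $\R^r$ onto $(\im A)^\perp$. We let it depend smoothly on $A$ and be the standard inclusion at $du_0(0)$. Also put $\mathbf t(A)=A(A^tA)^{-1}$. The second fundamental form of a map $u$ is then $\nu\mapsto\nabla^2u\cdot\mathbf n(du)\nu$. There is $\eta>0$ such that it lies in $\cO$ whenever $(du,\nabla^2u)$ is within $2\eta$ of $(du_0(0),\nabla^2u_0(0))$.

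\step{2}{The induction hypothesis.}

Let $\rho_0$ be large, and define
\[
\rho_{m+1}=\rho_m^{1.01},\qquad \beta_m=\rho_m^{20000},\qquad\text{so that}\qquad\beta_{m+1}=\beta_m\rho_m^{200}.
\]
Let $B_m$ be the ball centered at $0$ with radius $4\beta_0^{-1}-\sum_{i<m}\beta_i^{-1}\ge2\beta_0^{-1}$. Put $L=10^5$, so that $\rho_m^{-L}=\beta_m^{-5}$. We will construct smooth maps $u_m:B_m\to\R^N$ with
\begin{align}
|g-du_m\cdot du_m|&\le\beta_m^{-2}\rho_m^{-159},\label{ind1}\\
|\nabla^3u_m|&\le\beta_m\rho_m^{-100},\label{ind2}\\
|\nabla^pu_m|&\le(\beta_m/\rho_m)^p\qquad(1\le p\le L),\label{ind3}
\end{align}
and, on $B_{m+1}$,
\begin{equation}\label{increment}
\|u_{m+1}-u_m\|_{C^2}\le C\rho_m^{-3},\qquad \|u_{m+1}-u_m\|_{C^3}\le C\beta_m\rho_m^{97}.
\end{equation}
All constants will be independent of $m$ and $\rho_0$. If $\rho_0$ is large, then $u_0$ satisfies \eqref{ind1}--\eqref{ind3}. Moreover, \eqref{increment} at the earlier stages keeps $(du_m,\nabla^2u_m)$ within $\eta$ of $(du_0(0),\nabla^2u_0(0))$.

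\step{3}{Smoothing and rescaling.}

Suppose that $u=u_m$ has been constructed, and write $\rho=\rho_m$ and $\beta=\beta_m$. Fix a smooth kernel supported in the open unit ball, with integral one and with vanishing moments of orders $1,\dots,L$. Let $\tilde u$ and $\tilde g$ be the convolutions of $u$ and $g$ with this kernel at scale $\beta^{-1}$. They are defined on $B_{m+1}$. From \eqref{ind2} we get
\begin{equation}\label{moll}
\|\tilde u-u\|_{C^2}\le C\rho^{-100},\qquad |\nabla^{3+p}\tilde u|\le C_p\beta^{1+p}\rho^{-100}\quad(p\ge0).
\end{equation}
From \eqref{ind3} we get
\[
|d\tilde u-du|\le C\beta\rho^{-L}=C\beta^{-4},\qquad |\nabla^p\tilde u|\le C_p\beta^p\rho^{-\min(p,L)}\quad(p\ge1).
\]
Since $g\in C^3$, we also have $|\tilde g-g|\le C\beta^{-3}$ and $|\nabla^p\tilde g|\le C_p\beta^{p-3}$ for $p\ge3$.

For $y=\beta x$ in $\Omega=\beta B_{m+1}$, define
\[
h(y)\nu=\nabla^2\tilde u(x)\cdot\mathbf n(d\tilde u(x))\nu,\qquad E(y)=\beta^2(\tilde g-d\tilde u\cdot d\tilde u)(x).
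\]
By \eqref{moll}, $h$ takes values in $\cO$ and $|\nabla^{p+1}h|\le C_p\rho^{-100}$. The other estimates, together with \eqref{ind1} and the product rule, give
\[
|E|\le C\rho^{-159},\qquad |\nabla^pE|\le C_p\beta^{-1}\quad(p\ge L).
\]
The ball $\Omega$ has radius at least $2$, so interpolation yields $|\nabla^pE|\le C_p\rho^{-159}$ for every $p$. Hence Theorem \ref{thm_waves} applies, and it provides $F$ and $w$.

\step{4}{The new map.}

Put $u_{m+1}=\tilde u+v$, where
\[
v(x)=\beta^{-2}\,\mathbf n(d\tilde u)F(\beta x)+\tfrac12\beta^{-3}\,\mathbf t(d\tilde u)w(\beta x).
\]
The matrices $\mathbf n(d\tilde u)$ and $\mathbf t(d\tilde u)$ have bounded derivatives of all orders in $y$. Therefore
\[
\|v\|_{C^2}\le C\rho^{-3},\qquad |\nabla^3v|\le C\beta\rho^{97},\qquad |\nabla^pv|\le C_p(\beta\rho^{188})^p .
\]
With \eqref{ind2} and \eqref{moll}, this proves \eqref{increment}. For large $\rho_0$ it also proves \eqref{ind2} and \eqref{ind3} for $m+1$, because
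\[
\beta_{m+1}\rho_{m+1}^{-100}=\beta\rho^{99},\qquad \beta_{m+1}/\rho_{m+1}\ge\beta\rho^{198}.
\]

To estimate the metric, note that $d\tilde u\cdot v=\frac12\beta^{-3}w(\beta x)$. The first derivatives in $x$ of $\mathbf n(d\tilde u)$ and $\mathbf t(d\tilde u)$ are bounded, so $dv$ differs from $\beta^{-1}\mathbf n(d\tilde u)(dF)(\beta x)$ by at most $C\beta^{-2}\rho^{188}$. By \eqref{parts},
\begin{align*}
du_{m+1}\cdot du_{m+1}-d\tilde u\cdot d\tilde u&=2\sym\nabla(d\tilde u\cdot v)-2v\cdot\nabla^2\tilde u+dv\cdot dv\\
&=\beta^{-2}\big(\sym\nabla w-2h(F)+dF\cdot dF\big)(\beta x)+E_1,
\end{align*}
where $|E_1|\le C\beta^{-3}\rho^{188}$. It follows that
\[
|g-du_{m+1}\cdot du_{m+1}|\le C\beta^{-2}\rho^{-567}.
\]
Since $\beta_{m+1}^{-2}\rho_{m+1}^{-159}\ge\beta^{-2}\rho^{-561}$, this proves \eqref{ind1} for $m+1$ when $\rho_0$ is large.

\step{5}{Convergence.}

Interpolating in \eqref{increment} on the ball of radius $2\beta_0^{-1}$ gives
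\[
\|u_{m+1}-u_m\|_{C^{2,\alpha}}\le C\rho_m^{-3+20100\alpha}=C\rho_m^{-0.99}.
\]
Thus $u_m$ converges in $C^{2,\alpha}$, and the limit is isometric by \eqref{ind1}. In particular it is an immersion, so it is an embedding near $0$.
\end{proof}

For the second theorem we combine this with the jet counting argument of \cite{GR}.

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Let $k=nn_*$. The $(k-1)$-jet of $du\cdot du$ at a point is a polynomial function of the $k$-jet of $u$, and this function does not depend on the point. The dimensions of the two jet spaces satisfy
\[
N\binom{n+k}n\le(n_*-1)\Big(1+\frac1{n_*}\Big)\binom{n+k-1}n<n_*\binom{n+k-1}n .
\]
Hence some nonzero polynomial vanishes on the $(k-1)$-jets of all metrics induced by $C^k$ maps into $\R^N$. Choose a metric $g$ near $0$, with polynomial coefficients, whose jet at $0$ is not a zero of this polynomial. The same is then true at every point of a small ball, so no nonempty open subset of that ball has a $C^k$ isometric immersion into $\R^N$. By Theorem \ref{thm_main}, a smaller ball has a $C^{2,\alpha}$ isometric embedding into $\R^N$.
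\end{proof}

\appendix

\section{Additional proofs}\label{sec_appendix}

\begin{proof}[Proof of Lemma \ref{lem_gauss}]
Split $V$ into $\lfloor n/6\rfloor$ blocks $V_a=\R^6$ and one remaining block, and let $x_a$ be the component of $x\in V$ in $V_a$. Select $c$ pairs $a<b$ of the six-dimensional blocks. The quadratic forms $A_{ab}(x)=x_a\cdot x_b$ of the selected pairs are independent linear functionals on $S^2V$. Let $H_1$ be their common kernel.

The space $H_1$ is spanned by the spaces $S^2V_a$ of all the blocks, and by the products $\xi\eta$ with $\xi\in V_a$ and $\eta\in V_b$, where $\xi\cdot\eta=0$ if the pair is selected. For such a product, $\xi^2$, $\eta^2$ and $(\xi+\eta)^2$ all lie in $H_1$. Thus $H_1$ is spanned by squares. Summing $\xi^2\otimes\xi^2$ over a basis of squares gives a positive definite $P_1\in S^2H_1$ with $\cG(P_1)=0$.

We next show that $\cG|_{S^2H_1}$ is onto. Let $\ell$ be a linear functional on curvature tensors that vanishes on $\cG(S^2H_1)$. The quadratic form $\omega\mapsto\ell(\cG(\omega\otimes\omega))$ vanishes on $H_1$. It can therefore be written as
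\[
\sum A_{ab}(\omega)B_{ab}(\omega),
\]
where the sum is over the selected pairs and the $B_{ab}$ are linear functionals. Taking $\omega=x^2$ gives the polynomial identity $\sum A_{ab}(x)B_{ab}(x)=0$. We claim that the vector $(B_{ab})$ is obtained from $(A_{ab})$ by a constant antisymmetric matrix. This implies that the quadratic form is zero, and hence that $\ell=0$.

To prove the claim, split the identity according to the degrees in the separate blocks. Each part has total degree four, so it involves at most four blocks. Assign distinct indices $e(a,b)\in\{1,\dots,6\}$ to the pairs among these blocks. Give weight one to the $e(a,b)$th coordinates of $x_a$ and $x_b$, and weight zero to all other variables. The unique monomial of highest weight in $A_{ab}$ is then $x_{a,e(a,b)}x_{b,e(a,b)}$. These monomials are pairwise coprime, so the $A_{ab}$ in question form a regular sequence. Their syzygies are generated by the Koszul relations, and in degree four this is the claim.

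If $H'$ is close to $H_1$, then $\cG|_{S^2H'}$ is still onto, and its kernel contains a positive definite $P'$ close to $P_1$. Given a curvature tensor, take any preimage in $S^2H'$ and add a large multiple of $P'$. The result is positive definite, so it equals $\sum h_a\otimes h_a$ for a basis $(h_a)$ of $H'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_partition}]
Let $\psi(t)=\exp(-1/(4-t^2))$ for $|t|<2$, and $\psi(t)=0$ otherwise. Put
\[
\varphi(t)=\psi(t)\Big(\sum_{m\in\Z}\psi(t-m)^2\Big)^{-1/2},\qquad \chi(y)=\prod_{a=1}^n\varphi(y_a),
\]
and let $\eta(t)=\sum_mm\,\varphi(t-m)^2$. Then $\sum_l\chi_l^2=1$, and $\eta(t)-t$ is smooth and periodic.

Differentiation shows that $\eta'(t)$ is twice the covariance of $m$ and $(\log\psi)'(t-m)$ with respect to the probability weights $\varphi(t-m)^2$. As $\log\psi$ is strictly concave, both quantities increase strictly with $m$. At least three weights are positive, so $\eta'>0$. Define
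\[
q_l(y)=\sum_{a=1}^n\frac{\theta_a(y)}{\eta'(y_a)}\big(\eta(y_a)-l_a\big).
\]
Since $\sum_l\chi_l^2(\eta(y_a)-l_a)=0$, we get $\sum_l\chi_l^2\,dq_l=\theta$. The bounds hold because $1/\eta'(y_a)$ and $\eta(y_a)-l_a$ are bounded on $Q_l$, together with all their derivatives, uniformly in $l$.
\end{proof}

\end{document}
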